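\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\rmax}{\operatorname{\widetilde{max}}}

\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theor]{Remark}

\begin{document}

\title[Gromov width of homogeneous K\"ahler manifolds]
{Gromov width and symplectic packings of compact homogeneous K\"ahler manifolds}
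\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Gromov width of every compact homogeneous K\"ahler manifold, and
we solve the ball packing problem for all those that are not simply connected.
The only obstructions are the volume and the least area of a holomorphic sphere.
Both results follow from a packing theorem for ellipsoids in the product of a
symplectic torus and a projective manifold. Its proof degenerates the second
factor to a toric manifold and twists this over a non-algebraic complex torus.
We also treat products in which the torus is replaced by a surface of positive
genus, or the second factor by a Cartan domain.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $0<a_1\le\dots\le a_n$ let
\[
E(a)=\Big\{z\in\C^n\ \Big|\ \sum_{j=1}^n\frac{\pi|z_j|^2}{a_j}\le1\Big\}
\]
be the closed ellipsoid in $(\C^n,\omega_0)$, where
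$\omega_0=\sum dx_j\wedge dy_j$. The ball of capacity $c$ is
$B(c)=E(c,\dots,c)$. Finitely many ellipsoids \emph{pack} a $2n$-dimensional
symplectic manifold if they have neighbourhoods that embed symplectically with
pairwise disjoint images. The \emph{Gromov width} $c_G$ of the manifold is the
supremum of the $c$ for which the single ball $B(c)$ packs it.

The volume $\Vol=\int\omega^n/n!$ is an obstruction to packing. Gromov
\cite{Gromov} found that holomorphic curves give further ones. The basic problem
is to decide, for a given manifold, which obstructions form a complete list.

Homogeneous spaces are the natural test case. The Gromov width of complex
Grassmannians was found by Karshon and Tolman \cite{KT} and by Lu \cite{Lu}.
Loi, Mossa and Zuddas \cite{LMZ} showed that an irreducible Hermitian symmetric
space of compact type $(M,\omega_{FS})$, with lines of area $\pi$, has width
$\pi$. They also proved that
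\begin{equation}\label{LMZbound}
c_G(N\times M)\le\pi
\end{equation}
for every closed symplectic manifold $N$. The papers \cite{LMZ2,LZ} went on to
homogeneous K\"ahler manifolds with $b_2=1$.

A compact K\"ahler manifold with a transitive group of holomorphic isometries
is a K\"ahler product $T\times M$ of a flat torus and a flag manifold $M=G/P$
\cite{Matsushima}. Each factor by itself is understood. For flag manifolds,
Caviedes Castro \cite{CC} proved the sharp upper bound for the width, and Fang,
Littelmann and Pabiniak \cite{FLP} proved the matching lower bound for rational
coadjoint orbits of simple groups. For tori, Entov and Verbitsky \cite{EV,EV2}
proved that volume is the only obstruction to packing by balls or ellipsoids,
after work of Latschev, McDuff and Schlenk \cite{LMS} in dimension four.

These results do not determine the width of $T\times M$. A product can contain
much larger balls than one of its factors: Polterovich observed that
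$T^2\times\R^{2m}$ has infinite width, however small the torus. In dimension
four, the packing problem for $T^2\times S^2$ and the other ruled surfaces was
solved by Biran \cite{Biran} with Seiberg--Witten theory, which is not available
in higher dimensions. There one has explicit packings of some special products
\cite{SchlenkHand}, and the recent solution by OpenAI \cite{OpenAI} of the
problem of packing a ball by balls, which uses toric bundles over surfaces.

This paper determines the width and all ball packings of $T\times M$, in every
dimension and for all sizes of the two factors.

\section{Statements of the main results}

A \emph{symplectic torus} is a quotient $\R^{2k}/\Lambda$ with a constant
symplectic form, rational or not. Flag manifolds carry an arbitrary invariant
K\"ahler form, and products carry the product form. For a flag manifold $M$ let
$w(M)$ be the least area of a holomorphic sphere in $M$, with
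$w(\mathrm{pt})=\infty$. Thus $w(M)=\pi$ for the spaces in \eqref{LMZbound}.

\begin{theor}\label{main1}
Let $(T\times M,\omega)$ be a compact homogeneous K\"ahler manifold of complex
dimension $n$, where $T$ is a flat torus and $M$ is a flag manifold. Then
\[
c_G(T\times M,\omega)=\min\Big\{w(M),\ \Big(\int_{T\times M}\omega^n\Big)^{1/n}\Big\}.
\]
\end{theor}

\begin{theor}\label{main2}
Let $N$ be a symplectic torus of positive dimension, or a closed symplectic
surface of positive genus. Let $M$ be a flag manifold of positive dimension, and
let $2n=\dim_\R(N\times M)$. The balls $B(c_1),\dots,B(c_l)$ pack
$(N\times M,\omega)$ if and only if
\[
\max_i c_i<w(M)\qquad\text{and}\qquad\sum_{i=1}^l c_i^n<\int_{N\times M}\omega^n .
\]
If $M=\CP^1$, the ellipsoids $E(a^1),\dots,E(a^l)$ pack $N\times M$ if and only
if $a^i_1<w(M)$ for all $i$ and their total volume is less than
$\Vol(N\times M)$.
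\end{theor}

So for these $N$, inequality \eqref{LMZbound} is an equality whenever volume
allows. Moreover, no obstruction involving several balls, such as Gromov's
two-ball obstruction in $\CP^m$, remains after multiplication by $N$.

The constructions do not use the homogeneity of $M$. For a projective manifold
$X$ with a K\"ahler form $\omega$, put
\[
\epsilon(X,\omega)=\sup_{x\in X}\epsilon([\omega],x),\qquad
\epsilon([\omega],x)=\inf_{C\ni x}\frac{\int_C\omega}{\mult_xC},
\]
where $C$ runs over irreducible curves. This is the Seshadri constant at a very
general point.

\begin{theor}\label{main3}
Let $N$ be as in Theorem \ref{main2}. Let $X$ be a projective manifold of
complex dimension $m\ge1$, with a K\"ahler form $\omega$ whose class lies in the
real N\'eron--Severi space. Let $Y\subsetneq X$ be a closed analytic subset. Let
$E(a^1),\dots,E(a^l)$ be ellipsoids of the same dimension as $N\times X$ with
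\[
a^i_m<\epsilon(X,\omega)\qquad(i=1,\dots,l).
\]
Then they pack $N\times(X\setminus Y)$ if and only if
$\sum_i\Vol E(a^i)<\Vol(N\times X)$.
\end{theor}

Only the $m$ smallest parameters of each ellipsoid are restricted, and $N$
enters only through its volume. Taking for $Y$ the cut locus of a Hermitian
symmetric space gives a result for Cartan domains. As in \cite{LMZ}, these carry
the flat form $\omega_0$ and are normalized to have width $\pi$.

\begin{theor}\label{main4}
Let $N$ be as in Theorem \ref{main2}. Let
$\Omega=\Omega_1\times\dots\times\Omega_s$ be a product of Cartan domains, with
the form $\lambda_1\omega_0\oplus\dots\oplus\lambda_s\omega_0$, $\lambda_j>0$.
The balls $B(c_1),\dots,B(c_l)$ pack $N\times\Omega$ if and only if
$\max_ic_i<\pi\min_j\lambda_j$ and their total volume is less than
$\Vol(N\times\Omega)$.
\end{theor}

The main case of Theorem \ref{main3} is that of a torus $T$ of real dimension at
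least four. The method of \cite{MP,LMS,EV} obtains packings from K\"ahler classes
on blow-ups, for a complex structure with few subvarieties. A product complex
structure on $T\times X$ cannot serve, because the subvarieties
$T\times\{x\}$ bound the balls by the size of $T$.

We remove these subvarieties in two steps. First we replace $X$ by a toric
manifold $P$ of almost the same volume. Then we replace $T\times P$ by a flat
$P$-bundle with dense monodromy over a very general complex torus. The second
step does not change the symplectic manifold. However, every proper subvariety
through a general point now lies in a fibre (Lemma \ref{subvar}), where the
Seshadri constant controls it.

Over a surface the flat bundle is projective and this argument fails. That case
is an application of the comparison lemma of \cite{OpenAI}, which is used
nowhere else in the paper.

Section \ref{sectools} contains two lemmas on K\"ahler forms, and Section
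\ref{secchart} constructs the toric domain in $X$. Sections \ref{sectorus} and
\ref{secsurface} treat tori and surfaces. The theorems are deduced in Section
\ref{secproofs}.

\section{Toric K\"ahler forms and a transfer lemma}\label{sectools}

On $\C^m$ we write $p_j=\pi|z_j|^2$ and $\theta_j=\arg z_j/2\pi$, so that
$\omega_0=\sum dp_j\wedge d\theta_j$. Hamiltonian vector fields satisfy
$\iota_{X_H}\omega=-dH$, and $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

We fix a regularized maximum $\rmax$. It is smooth, convex and nondecreasing,
commutes with adding constants, and equals $\max$ when its two arguments differ
by at least $1$. It preserves plurisubharmonicity, and also the strict
inequality $\omega+dd^cu>0$.

A \emph{lower polytope} is a compact set $\Delta\subset\R^m_{\ge0}$ cut out by
finitely many inequalities $\langle v,p\rangle\le c$ with $v\in\R^m_{\ge0}$ and
$c>0$. An example is the simplex
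$\Sigma(r)=\{p\in\R^m_{\ge0}\mid\sum p_j\le r\}$. We put
\[
V(\Delta)=\{z\in\C^m\mid p(z)\in\Delta\},
\]
so that $\Vol V(\Delta)$ is the Lebesgue volume $\vol\Delta$. A finite set
$A\subset\N^m$ is a \emph{lower set} if it contains the basis vectors
$e_1,\dots,e_m$, and $\alpha-e_j\in A$ whenever $\alpha\in A$ and $\alpha_j>0$.

\begin{lem}\label{toric}
Let $A\subset\N^m$ be a lower set and let $d>0$. Put
\[
\Delta=\frac1d\conv A,\qquad
\varphi_A(w)=\frac1d\log\sum_{\alpha\in A}|w^\alpha|^2 .
\]
Then $\Delta$ is a lower polytope and $dd^c\varphi_A$ is a K\"ahler form on
$\C^m$. For each $\vartheta\in(0,1)$, a neighbourhood of $V(\vartheta\Delta)$
embeds symplectically in a bounded subset of $(\C^m,dd^c\varphi_A)$.
\end{lem}

\begin{proof}
Setting a coordinate equal to zero maps $A$, and hence $\Delta$, into itself. By
convexity, $\Delta$ is stable under lowering a coordinate. So every facet not
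contained in a coordinate hyperplane has a nonnegative outer normal, and
$\Delta$ is a lower polytope. The form is K\"ahler because
$0,e_1,\dots,e_m\in A$.

Regard $\varphi_A$ as a function of $y_j=|w_j|^2$. Its partial derivatives are
positive, so
\[
\Xi(w)_j=w_j\Big(\frac1\pi\frac{\partial\varphi_A}{\partial y_j}\Big)^{1/2}
\]
defines a smooth map $\C^m\to\C^m$. It preserves the angles and satisfies
$p_j\circ\Xi=y_j\,\partial\varphi_A/\partial y_j$. Hence
$\Xi^*\omega_0=dd^c\varphi_A$.

Consider the stratum where $w_j\ne0$ exactly for $j\in I$. In the variables
$\xi_j=\log y_j$, $j\in I$, the map $p\circ\Xi$ is the gradient of
$\frac1d\log\sum_{\alpha\in A\cap\R^I}e^{\langle\alpha,\xi\rangle}$. This
gradient is a diffeomorphism from $\R^I$ onto the relative interior of
$\Delta\cap\R^I$. Thus $\Xi$ is an open embedding whose image contains the
compact set $V(\vartheta\Delta)$.
\end{proof}

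We will use the following local form of Moser's argument. Let $U'\Subset U''$ be
concentric balls, or finite disjoint unions of such. Suppose closed forms
$\beta_\nu$ converge smoothly on $\overline{U''}$ to a symplectic form $\beta$.
Then $(U',\beta)$ embeds symplectically in $(U'',\beta_\nu)$ for large $\nu$.
Indeed, the radial primitives of $\beta_\nu-\beta$ tend to zero, hence so do the
Moser vector fields, and their flows exist on $U'$ up to time one.

\begin{lem}\label{transfer}
Let $(Z,J,\omega)$ be a compact K\"ahler $n$-fold and $D\subset Z$ an effective
divisor. Let $\eta$ be a closed real $2$-form with $\eta(v,Jv)=0$ for all $v$.
Let $\beta$ be a symplectic form on a finite disjoint union $U$ of open balls in
$\C^n$. Suppose there are K\"ahler forms $\omega_\nu\in[\omega]$ and smooth
embeddings $f_\nu:U\to Z\setminus D$ such that
\[
f_\nu^*(\omega_\nu+\eta)\longrightarrow\beta\quad\text{in }C^\infty_{\rm loc}(U).
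\]
Then every relatively compact open subset of $(U,\beta)$ embeds symplectically
in $(Z\setminus D,\omega+\eta)$.
\end{lem}

\begin{proof}
Choose unions of concentric balls $U'\Subset U''\Subset U$ such that $U'$
contains the given subset. Write $\omega_\nu=\omega+dd^cu_\nu$. Let $s$ be the
canonical section of $\mathcal O(D)$, and let $\Theta$ be the Chern form of a
Hermitian metric on this bundle. Choose $\delta_\nu>0$ so small that
$\omega_\nu-\delta_\nu\Theta>0$ and $\delta_\nu f_\nu^*\Theta\to0$ smoothly on
$\overline{U''}$. Put
\[
u'_\nu=\rmax\big(u_\nu+\delta_\nu\log|s|^2+C_\nu,\ 0\big),
\]
with $C_\nu$ so large that the first argument exceeds $1$ on
$f_\nu(\overline{U''})$.

The function $u'_\nu$ is smooth and vanishes near $D$. The form
$\omega'_\nu=\omega+dd^cu'_\nu$ is K\"ahler, and it equals
$\omega_\nu-\delta_\nu\Theta$ on $f_\nu(\overline{U''})$. By the local Moser
argument, $(U',\beta)$ embeds in $(Z\setminus D,\omega'_\nu+\eta)$ for large
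$\nu$.

The forms $\omega+\eta+t\,dd^cu'_\nu$, $0\le t\le1$, tame $J$ and so are
symplectic. The primitive $d^cu'_\nu$ has compact support in $Z\setminus D$.
Moser's theorem therefore identifies $(Z\setminus D,\omega'_\nu+\eta)$ with
$(Z\setminus D,\omega+\eta)$.
\end{proof}

\section{Toric domains in projective manifolds}\label{secchart}

The next proposition is a variant of theorems of Kaveh \cite{Kaveh} and Witt
Nystr\"om \cite{WN}, and the degeneration in its proof is theirs. We need real
classes, the set $Y$ and a lower polytope, so we give the proof. The last of
these comes from differentiating with respect to the base point, as in
\cite{EKL}.

\begin{prop}\label{chart}
Let $X,\omega,Y$ be as in Theorem \ref{main3}. Let $0<r<\epsilon(X,\omega)$ and
$v<\Vol X$. There is a rational lower polytope $\Delta\subset\R^m$ such that
$\vol\Delta>v$, $\Sigma(r)\subset\vartheta\Delta$ for some $\vartheta<1$, and a
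neighbourhood of $V(\Delta)$ embeds symplectically in $(X\setminus Y,\omega)$.
\end{prop}

\begin{proof}
Enlarge $Y$ to an effective divisor $D$, and choose $x_0$ with
$\epsilon([\omega],x_0)>r$. For small $\delta>0$ choose a rational class $\ell$
such that $[\omega]-\ell$ and $\ell-(1-\delta)[\omega]$ are ample. Then
$\epsilon(\ell,x_0)>r$ and $\ell^m/m!>v$. By \cite[Theorem 5.1.17]{Laz}, there is
a very ample line bundle $L$, of class $d\ell$, that separates $j_0$-jets at
$x_0$ for some $j_0>dr$. It then separates $j_0$-jets at all points of a
coordinate ball $U$ around $x_0$. Trivialize $L$ over $U$.

\smallskip\noindent\emph{The exponents form a lower set.}
Order $\N^m$ first by total degree and then lexicographically. For $x\in U$, let
$A_\nu(x)$ be the set of least exponents in the Taylor expansions at $x$ of the
nonzero sections of $L^\nu$. It has $h^0(L^\nu)$ elements. By jet separation and
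multiplication of sections, it contains every $\alpha$ with
$|\alpha|\le\nu j_0$.

Let $H_{\nu,\alpha}(y)$ be the space of sections of $L^\nu$ whose expansion at
$y$ has no exponent smaller than $\alpha$. It is the kernel of a finite matrix
depending holomorphically on $y$. By Baire's theorem, we may fix
$x\in U\setminus D$ at which all these matrices have their maximal rank. Write
$A_\nu=A_\nu(x)$.

Let $\alpha\in A_\nu$ with $\alpha_j>0$. The spaces $H_{\nu,\alpha}(y)$ form a
holomorphic vector bundle near $x$. So there is a holomorphic family of global
sections
\[
s_y=\sum_{\beta\ge\alpha}c_\beta(y)(z-y)^\beta,\qquad c_\alpha(x)\ne0 .
\]
The section $\partial s_y/\partial y_j|_{y=x}$ has least exponent $\alpha-e_j$.
Hence $A_\nu$ is a lower set.

\smallskip\noindent\emph{Volume.}
The multiplicity of a divisor is at most its degree, so $|\alpha|\le\nu(L^m)$ on
$A_\nu$. Thus only $O(\nu^{m-1})$ elements of $A_\nu$ have a zero coordinate. For
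each other element $\alpha$, the cube $\alpha-[0,1]^m$ lies in $\conv A_\nu$.
Therefore
\[
\vol\conv A_\nu\ge h^0(L^\nu)-O(\nu^{m-1}).
\]
Fix $\nu$ so large that $\Delta_1=\frac1{\nu d}\conv A_\nu$ has volume greater
than $v$. Note that $\Delta_1\supset\Sigma(j_0/d)$. Let
$\Delta=\vartheta_1\Delta_1$, with $\vartheta_1<1$ rational and close to $1$.
This polytope has the first two required properties.

\smallskip\noindent\emph{The embedding.}
Choose a basis $(s_\alpha)_{\alpha\in A_\nu}$ of $H^0(L^\nu)$ such that
$s_\alpha$ has lowest term $(z-x)^\alpha$. Put $\gamma_j=1+\delta_1^{\,j}$. For
small $\delta_1>0$ we have
$\langle\gamma,\alpha\rangle<\langle\gamma,\beta\rangle$ whenever
$\alpha\in A_\nu$ and $\beta>\alpha$. Fix a K\"ahler form
$\omega'\in[\omega]-\ell$. For $\tau>0$ put
\[
\omega_\tau=\omega'+\frac1{\nu d}\,dd^c\log\sum_{\alpha\in A_\nu}
\big|\tau^{-\langle\gamma,\alpha\rangle}s_\alpha\big|^2,\qquad
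f_\tau(w)=x+(\tau^{\gamma_1}w_1,\dots,\tau^{\gamma_m}w_m).
\]
Each $\omega_\tau$ is a K\"ahler form in $[\omega]$. As $\tau\to0$, we have
$f_\tau^*\omega'\to0$ and
$\tau^{-\langle\gamma,\alpha\rangle}s_\alpha\circ f_\tau\to w^\alpha$, smoothly
on compact subsets of $\C^m$. So $f_\tau^*\omega_\tau$ converges to the form of
Lemma \ref{toric}, for the set $A_\nu$ and the constant $\nu d$. Lemma
\ref{toric} and Lemma \ref{transfer}, with $\eta=0$, give the embedding.
\end{proof}

\section{Flat toric bundles over non-algebraic tori}\label{sectorus}

This section and the next prove the following model case of Theorem \ref{main3}.

\begin{prop}\label{model}
Let $N$ be as in Theorem \ref{main2}, of real dimension $2k$, and let $n=k+m$.
Let $\Delta\subset\R^m$ be a rational lower polytope with
$\Sigma(r)\subset\vartheta\Delta$ for some $\vartheta<1$. Suppose the ellipsoids
$E(a^1),\dots,E(a^l)\subset\C^n$ satisfy $a^i_m<r$ and
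$\sum_i\Vol E(a^i)<\Vol N\cdot\vol\Delta$. Then they pack
$N\times\Int V(\Delta)$.
\end{prop}

After decreasing $r$ slightly, we may assume it is rational. Choose rational
numbers $b^i_j>a^i_j$ such that
\begin{equation}\label{bchoice}
b^i_j<r\quad(j\le m),\qquad
\sum_{i=1}^l\frac{b^i_1\cdots b^i_n}{n!}<\Vol N\cdot\vol\Delta .
\end{equation}
Write $b^i_j=\kappa^i_j/d$ with positive integers $\kappa^i_j$ and $d$. For the
rest of this section, $N=(T,\omega_T)$ with $T=\R^{2k}/\Lambda$ and $k\ge2$.

\medskip\noindent{\bf The fibre.}
The normal fan of $\Delta$ has a smooth projective refinement. This refinement
is the normal fan of a rational polytope $Q_0\subset(0,\infty)^m$. Put
$Q=\vartheta'\Delta+\delta Q_0$, where $\vartheta'\in(\vartheta,1)$ and
$\delta>0$ are rational, $\vartheta'$ is close to $1$ and $\delta$ is small. Then
$Q$ is a Delzant polytope in $\Int\Delta$. It contains a rational translate of
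$\Sigma(r)$, and \eqref{bchoice} still holds with $\vol Q$ in place of
$\vol\Delta$.

Let $(P,\omega_P)$ be the toric K\"ahler manifold with moment polytope $Q$. Its
open orbit $P^\circ$ is symplectomorphic to $(\R/\Z)^m\times\Int Q$, which is an
open subset of $V(\Delta)$.

For sufficiently divisible $\nu$, the polytope $\nu Q$ contains a lattice
translate of $\Sigma(\nu r)$. The corresponding monomials separate $\nu r$-jets
at every $y\in P^\circ$. Thus $\epsilon([\omega_P],y)\ge r$. By
\cite[Proposition 5.1.9]{Laz},
\begin{equation}\label{seshP}
\int_W\omega_P^e\ge r^e\mult_yW
\end{equation}
for every irreducible subvariety $W\subset P$ of dimension $e\ge1$ through $y$.

\medskip\noindent{\bf The base.}
As in \cite{LMS,EV}, we use a complex structure that is only tamed by
$\omega_T$. Let $J_0$ be a constant complex structure compatible with
$\omega_T$. The next lemma is well known.

\begin{lem}\label{generic}
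There are constant complex structures $J$, arbitrarily close to $J_0$, such that
the only irreducible analytic subsets of $(T,J)$ are $T$ and its points.
\end{lem}

\begin{proof}
A subvariety of codimension $j$, with $0<j<k$, has a nonzero rational class
$\xi\in\bigwedge^{2j}(\R^{2k})^*$ of type $(j,j)$. So $J$, acting as a
derivation, annihilates $\xi$. For fixed $\xi$, this condition defines a real
analytic subset of the connected orbit $GL^+(2k,\R)\cdot J_0$. The subset is
proper, because the orbit spans $\mathfrak{sl}(2k,\R)$, which annihilates no
nonzero vector of $\bigwedge^{2j}(\R^{2k})^*$. Now apply Baire's theorem.
\end{proof}

For such a $J$ write $\omega_T=\omega'+\eta$, where $\omega'$ is the
$(1,1)$-part. Both forms are constant, and $\eta(v,Jv)=0$. We fix $J$ so close to
$J_0$ that $\omega'$ is K\"ahler and
\begin{equation}\label{volZ}
\sum_i\frac{b^i_1\cdots b^i_n}{n!}<\Vol(T,\omega')\cdot\vol Q .
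\end{equation}
Since $k\ge2$, the torus $(T,J)$ has no nonzero effective divisor.

\medskip\noindent{\bf The bundle.}
Choose a linear map $\rho:\R^{2k}\to\R^m$ such that $\rho(\Lambda)$ has dense
image in $(\R/\Z)^m$. Let $\lambda\in\Lambda$ act on $\R^{2k}\times P$ by
$(x,y)\mapsto(x+\lambda,\rho(\lambda)\cdot y)$, using the action of $(\R/\Z)^m$
on $P$. Put
\[
Z=(\R^{2k}\times P)/\Lambda,\qquad Z^\circ=(\R^{2k}\times P^\circ)/\Lambda,
\qquad D=Z\setminus Z^\circ .
\]
Then $Z$ is a compact complex $n$-fold with a holomorphic projection
$\pr:Z\to(T,J)$, and $D$ is a divisor. The form $\omega'+\omega_P$ descends to a
K\"ahler form $\omega_Z$, whose volume is the right side of \eqref{volZ}. We also
write $\eta$ for $\pr^*\eta$.

\begin{lem}\label{untwist}
$(Z^\circ,\omega_Z+\eta)$ is symplectomorphic to
$(T\times P^\circ,\omega_T\oplus\omega_P)$.
\end{lem}

\begin{proof}
Both are quotients of $\R^{2k}\times(\R/\Z)^m\times\Int Q$ with the form
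$\omega_T+\sum dp_j\wedge d\theta_j$. Let $S_\lambda$ translate $x$ by $\lambda$,
and let $R_\lambda$ translate $\theta$ by $\rho(\lambda)$. The deck
transformations are $S_\lambda$ for the product and $S_\lambda R_\lambda$ for
$Z^\circ$.

The Hamiltonian $H=\langle p,\rho(x)\rangle$ has a complete flow, since $p$ and
$\dot x$ are constant along its trajectories. Let $\Phi$ be its time-one map. We
have $H\circ S_\lambda=H+\langle p,\rho(\lambda)\rangle$. The second summand
Poisson commutes with $H$ and has time-one map $R_\lambda$. Hence
$\Phi S_\lambda=S_\lambda R_\lambda\Phi$, and $\Phi$ descends to the quotients.
\end{proof}

\begin{lem}\label{subvar}
An irreducible analytic subset $W\subsetneq Z$ that meets $Z^\circ$ is contained
in a fibre of $\pr$.
\end{lem}

\begin{proof}
By Lemma \ref{generic}, $\pr(W)$ is a point or $T$. We assume $\pr(W)=T$ and show
that $W\subset D$.

For sufficiently divisible $\nu$, the polytope $\nu Q$ defines an equivariant
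ample line bundle on $P$. It induces a relatively ample line bundle $\mathcal L$
on $Z$. The monomial sections give a splitting
\[
\pr_*\mathcal L=\bigoplus_{\chi\in\nu Q\cap\Z^m}F_\chi
\]
into unitary flat line bundles. By the choice of $\rho$, their monodromies are
pairwise distinct. The $F_\chi$ are then pairwise non-isomorphic as holomorphic
bundles. Indeed, an isomorphism lifts to an entire function with periodic
modulus, which must be constant.

Let $\mathcal S=\pr_*(\mathcal I_W\otimes\mathcal L)$, a coherent subsheaf of
$\pr_*\mathcal L$. For large $\nu$, the map
$\pr^*\mathcal S\to\mathcal I_W\otimes\mathcal L$ is onto, by the relative form
of Serre's theorem \cite[Chapter IV, \S2]{BS}. Since $W\ne Z$, we get
$\mathcal S\ne0$. Choose a minimal set $I$ of weights such that
\[
\mathcal S_I=\mathcal S\cap\bigoplus_{\chi\in I}F_\chi\ne0 .
\]
By minimality, each projection $\mathcal S_I\to F_\chi$, $\chi\in I$, is
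injective. So the double dual of $\mathcal S_I$ is a line bundle with a nonzero
map to each of these $F_\chi$. As $T$ has no divisors, these maps are
isomorphisms. Therefore $I$ consists of one weight $\chi$.

It follows that the monomial of weight $\chi$ vanishes on the part of $W$ lying
over a nonempty open subset of $T$. Monomials do not vanish on $P^\circ$. Thus
$D$ contains a nonempty open subset of $W$, and hence all of $W$.
\end{proof}

\noindent{\bf Potentials with prescribed poles.}
Choose points $x_1,\dots,x_l\in Z^\circ$ in distinct fibres. Choose coordinate
balls $U_i\Subset Z^\circ$ centred at them, with disjoint closures. In each, let
$z_1,\dots,z_m$ come from $P$ and $z_{m+1},\dots,z_n$ from $T$. Let $g_i$ be a
smooth function near $\overline{U_i}$ with $dd^cg_i=\omega_Z$, and put
\[
\psi_i(z)=\frac1d\log\sum_{j=1}^n|z_j|^{2\kappa^i_j}.
\]

We need the following result. The existence of a K\"ahler current is due to
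Demailly and P\u aun \cite[Theorem 0.5]{DP}. The description of its singular set
is due to Collins and Tosatti \cite[Theorem 1.1]{CT}, combined with
\cite[Theorem 3.17]{Boucksom}.

\begin{lem}\label{null}
Let $\alpha$ be a nef $(1,1)$-class with $\alpha^n>0$ on a compact K\"ahler
$n$-fold. Then $\alpha$ contains a K\"ahler current that is smooth outside the
union of the positive-dimensional irreducible subvarieties $W$ with
$\alpha^{\dim W}\cdot W=0$.
\end{lem}

\begin{lem}\label{poles}
There are $\delta>0$ and a smooth function $\varphi$ on
$Z\setminus\{x_1,\dots,x_l\}$ such that $\omega_Z+dd^c\varphi>0$, and
$\varphi\le(1+\delta)\psi_i+O(1)$ near each $x_i$.
\end{lem}

\begin{proof}
Let $\mathfrak a$ be the ideal sheaf generated at $x_i$ by
$z_1^{\kappa^i_1},\dots,z_n^{\kappa^i_n}$, and trivial elsewhere. Let
$\sigma:\widetilde Z\to Z$ be a composition of blow-ups, with smooth centres over
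the $x_i$, such that $\mathfrak a\mathcal O_{\widetilde Z}=\mathcal O(-G)$ for an
effective divisor $G$. The manifold $\widetilde Z$ is K\"ahler. Put
\[
\alpha_t=\sigma^*[\omega_Z]-\frac td\,[G].
\]

\smallskip\noindent\emph{Intersection numbers.}
An irreducible subvariety of $\widetilde Z$ of dimension $e\ge1$, not contained
in $G$, is the strict transform $\widetilde W$ of some $W\subset Z$. We claim that
$\alpha_t^e\cdot\widetilde W>0$ for $0\le t\le1$. By \cite[\S4.3]{Fulton},
\[
\alpha_t^e\cdot\widetilde W=\int_W\omega_Z^e-
\Big(\frac td\Big)^e\sum_{x_i\in W}\mathrm e(\mathfrak a\mathcal O_{W,x_i}),
\]
where $\mathrm e$ is the Samuel multiplicity. The claim is clear if $W$ contains
no $x_i$. Otherwise Lemma \ref{subvar} leaves two cases.

If $W=Z$, the multiplicities are $\kappa^i_1\cdots\kappa^i_n$, and the claim
follows from \eqref{volZ}.

If $W$ lies in a fibre, it contains exactly one $x_i$. Put
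$\kappa=\max_{j\le m}\kappa^i_j$, so that $\kappa/d<r$. The ideal
$\mathfrak a\mathcal O_{W,x_i}$ contains $(z_1^\kappa,\dots,z_m^\kappa)$, which
is a reduction of the $\kappa$-th power of the maximal ideal. Its multiplicity is
therefore at most $\kappa^e\mult_{x_i}W$, and the claim follows from
\eqref{seshP}.

\smallskip\noindent\emph{The potential.}
The class $\alpha_0$ is nef. Let $t_1$ be the largest $t\in[0,1]$ for which
$\alpha_t$ is nef. By the claim and Lemma \ref{null}, $\alpha_{t_1}$ contains a
K\"ahler current $\mathcal T$ that is smooth outside $G$. Write
\[
\mathcal T+\frac{t_1}d[G]=\sigma^*\omega_Z+dd^c\varphi_0 ,
\]
and regard $\varphi_0$ as a smooth function on $Z\setminus\{x_1,\dots,x_l\}$.
There $\omega_Z+dd^c\varphi_0\ge c\,\omega_Z$ for some $c>0$.

If $f$ is a local equation of $G$, then $\varphi_0-\frac{t_1}d\log|f|^2$ is
locally bounded above, and $\sigma^*\psi_i-\frac1d\log|f|^2$ is smooth. Hence
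$\varphi_0\le t_1\psi_i+O(1)$ near $x_i$.

Let $\chi_i$ be a cutoff function supported in $U_i$ and equal to $1$ near $x_i$.
Put $\varphi=\varphi_0+\delta\sum\chi_i\psi_i$. The $\psi_i$ are plurisubharmonic,
so for small $\delta>0$ we have
\[
\omega_Z+dd^c\varphi>0,\qquad
\varphi\le(t_1+\delta)\psi_i+O(1)\quad\text{near }x_i .
\]

It remains to show that $t_1=1$. Otherwise choose $t$ with
$t_1<t<\min(1,t_1+\delta)$. On $U_i$, replace the potential $g_i+\varphi$ by
$\rmax(g_i+\varphi,\,t\psi_i-C)$. For large $C$, nothing changes near
$\partial U_i$. Near $x_i$ the new potential is $t\psi_i-C$. Pull the resulting
current back to $\widetilde Z$ and subtract $\frac td[G]$. This gives a smooth
semipositive form in $\alpha_t$. So $\alpha_t$ is nef, contrary to the choice of
$t_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model} for $k\ge2$]
Consider the lower sets
$A_i=\{\alpha\in\N^n\mid\sum_j\alpha_j/\kappa^i_j\le1\}$ and the functions
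$\varphi_{A_i}$ of Lemma \ref{toric}, with the constant $d$. Since
$a^i_j<b^i_j$, that lemma gives a Euclidean ball $B_R\subset\C^n$ such that a
neighbourhood of $E(a^i)$ embeds in a compact subset of
$(B_R,dd^c\varphi_{A_i})$ for every $i$.

For $\alpha\in A_i$ we have
$|w^\alpha|^2\le\max(1,\max_j|w_j|^{2\kappa^i_j})$. Hence, for a constant $C_0$,
\[
0\le\varphi_{A_i}\le\max(\psi_i,0)+C_0 .
\]
For $0<\tau\le1$ define, in the coordinates of $U_i$,
\[
f_{i,\tau}(w)=\big(\tau^{1/b^i_1}w_1,\dots,\tau^{1/b^i_n}w_n\big),\qquad
v_{i,\tau}=\varphi_{A_i}\circ f_{i,\tau}^{-1}+\log\tau^2-C .
\]
Since $\psi_i\circ f_{i,\tau}=\psi_i+\log\tau^2$, we get
$v_{i,\tau}\le\max(\psi_i,0)+C_0-C$. Let $\varphi$ be given by Lemma \ref{poles}.
Fix $C$, independently of $\tau$, such that $v_{i,\tau}<g_i+\varphi-1$ near
$\partial U_i$.

For small $\tau$, the set $f_{i,\tau}(B_R)$ lies in $U_i$. On it,
\[
v_{i,\tau}\ge\log\tau^2-C,\qquad g_i+\varphi\le(1+\delta)\log\tau^2+C_R ,
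\]
with $C_R$ independent of $\tau$. So $v_{i,\tau}>g_i+\varphi+1$ there, once
$\tau$ is small enough.

Define $\omega_\tau$ to be $dd^c\rmax(g_i+\varphi,v_{i,\tau})$ on $U_i$, and
$\omega_Z+dd^c\varphi$ elsewhere. This is a smooth K\"ahler form in
$[\omega_Z]$, and $f_{i,\tau}^*\omega_\tau=dd^c\varphi_{A_i}$ on $B_R$. Also
$f_{i,\tau}^*\eta\to0$ as $\tau\to0$. By Lemma \ref{transfer}, the ellipsoids pack
$(Z^\circ,\omega_Z+\eta)$. By Lemma \ref{untwist}, they pack
$T\times P^\circ\subset T\times\Int V(\Delta)$.
\end{proof}

\section{Toric domains over a surface of positive genus}\label{secsurface}

The method of this section is that of \cite{OpenAI}. We quote the Hamiltonian
comparison lemma from Section 2 of that paper, omitting a conclusion that we do
not need. A function on $V(\Delta)$ is \emph{toric} if it depends only on $p$.

\begin{lem}[\cite{OpenAI}]\label{comparison}
Let $\Delta$ be a lower polytope. Let $f:\Delta\to\R$ be continuous and concave,
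with $\int_\Delta f>0$ and $\inf_{\Delta\setminus\vartheta\Delta}f>0$ for some
$\vartheta\in(0,1)$. Then there are a smooth toric function $K$ and a Hamiltonian
isotopy preserving $V(\Delta)$, from the identity to a map $q$, such that
\[
(K-f)\circ q<K\quad\text{on }V(\Delta).
\]
\end{lem}

In \cite{OpenAI} this inequality is turned into ball packings by a deformation
supported on a handle. For a product the embedding can be written down directly.

\begin{proof}[Proof of Proposition \ref{model} for $k=1$]
Put $V=\Int V(\Delta)$ and
\[
h_i(p)=b^i_n\,\max\Big(1-\sum_{j\le m}\frac{p_j}{b^i_j},\ 0\Big).
\]
These functions are convex and supported in $\Sigma(r)\subset\vartheta\Delta$.
They satisfy $\int_\Delta h_i=b^i_1\cdots b^i_n/n!$. By \eqref{bchoice}, we can
choose $0<\mu<\mu'<\Vol N$ such that $f=\mu-\sum h_i$ has positive integral.

Let $K$ and $q$ be given by Lemma \ref{comparison}. Its inequality is strict on a
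compact set. So there are smooth toric functions $\tilde h_i\ge h_i$ whose sum
$h$ satisfies
\begin{equation}\label{gain}
\mu+K\circ q^{-1}-K>h\ge0 .
\end{equation}

Generate $q$ by a Hamiltonian $H_t$ that is $1$-periodic in $t$ and vanishes for
$|t|\le1/4$. Its flow satisfies $q_{t+1}=q_t\circ q$. On
$(\R/\mu'\Z)\times\R\times V$, with the form $ds\wedge dt+\omega_0$, the map
\[
\Psi(s,t,u)=\big(s-H_t(q_tu),\ t,\ q_tu\big)
\]
is symplectic. Reduce its second coordinate modulo $1$. We obtain a symplectic
covering of $T^2\times V$, where $T^2=(\R/\mu'\Z)\times(\R/\Z)$. Its deck group
is generated by $\gamma(s,t,u)=(s,t+1,q^{-1}u)$.

Put $F=\mu t+K(u)$ and
\[
\mathcal R=\{0<s<\mu,\ -h(u)<F<0\}.
\]
By \eqref{gain}, $F\circ\gamma-F>h\ge0$. So $F>0$ on $\gamma^j(\mathcal R)$ for
every $j\ge1$, and $\mathcal R$ embeds in $T^2\times V$.

The image misses $\{\mu<s<\mu',\ |t|<1/4\}\times V$. It therefore lies in
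$S\times V$, where $S$ is the complement of an open disc in $T^2$. The area of
$S$ is less than that of $N$, and $N$ has positive genus. So $S$ embeds
symplectically in $N$, and $\mathcal R$ embeds in $N\times V$.

Put $K_i=K+\tilde h_1+\dots+\tilde h_i$. The sets
\[
\mathcal R_i=\{0<s<\mu,\ 0<\mu t+K_i(u)<\tilde h_i(u)\}
\]
are disjoint subsets of $\mathcal R$. The time-one map of the Hamiltonian
$sK_i/\mu$ fixes $s$ and $p$, and adds $K_i/\mu$ to $t$. After rescaling $s$ and
$t$, it identifies $\mathcal R_i$ with $\{0<s<1,\ 0<t<\tilde h_i(u)\}$.

For every $\delta>0$, any bounded disc in $\C$ centred at the origin has a
symplectic embedding $\zeta\mapsto(s,t)$ into $(0,1)\times(0,\infty)$ with
$t<\pi|\zeta|^2+\delta$; see \cite{Traynor} or \cite[\S3.1]{SchlenkBook}. Since
$a^i_j<b^i_j$, for small $\delta$ we have $\pi|\zeta|^2+\delta<h_i(u)$ at all
points $(u,\zeta)$ near $E(a^i)$. So a neighbourhood of $E(a^i)$ embeds in
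$\mathcal R_i$.
\end{proof}

\section{The proofs of Theorems \ref{main1}, \ref{main2}, \ref{main3} and
\ref{main4}}\label{secproofs}

\begin{proof}[Proof of Theorem \ref{main3}]
The strict volume inequality is necessary, because the embeddings are defined on
neighbourhoods of the ellipsoids. Assume it holds. Choose $r$ and $v<\Vol X$ with
\[
\max_ia^i_m<r<\epsilon(X,\omega),\qquad\sum_i\Vol E(a^i)<v\,\Vol N .
\]
Let $\Delta$ be given by Proposition \ref{chart}. By Proposition \ref{model}, the
ellipsoids pack $N\times\Int V(\Delta)$, which embeds in $N\times(X\setminus Y)$.
\end{proof}

The remaining proofs need an upper bound for the width. It comes from genus-zero
Gromov--Witten invariants, as in \cite{Lu,LMZ,CC}. We use it in the form given by
Bonala and Cupit-Foutou \cite[Theorem 1.1]{BCF}: the Gromov width of a uniruled
projective manifold with a K\"ahler form is at most the area of any minimal
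rational curve. Here a rational curve is \emph{minimal} if it belongs to a
covering family whose members through a general point form a complete family.

\begin{lem}\label{flag}
Let $(M,\omega)$ be a flag manifold of positive dimension. Then $[\omega]$ lies in
the real N\'eron--Severi space, and $\epsilon(M,\omega)=w(M)$. If $N$ is a point
or is as in Theorem \ref{main2}, then $c_G(N\times M)\le w(M)$.
\end{lem}

\begin{proof}
The Schubert curves $C_1,\dots,C_s$ are smooth and rational, and they form a
basis of $H_2(M,\Z)$. The dual basis consists of globally generated line bundles
$L_j$, and $L=\bigotimes L_j$ is very ample. We have
$[\omega]=\sum\lambda_jc_1(L_j)$, where $\lambda_j$ is the area of $C_j$. Number
the curves so that $\lambda_1$ is the least of these. For any curve $C$ and any
point $x\in C$,
\[
\int_C\omega\ge\lambda_1(L\cdot C)\ge\lambda_1\mult_xC .
\]
Equality holds for the translates of $C_1$, which cover $M$. Thus
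$\epsilon(M,\omega)=\lambda_1=w(M)$.

Suppose first that $N$ is a point, a surface, or a torus with a rational form.
Then $N\times M$ is projective for a compatible complex structure. The curves in
the class of $\{\mathrm{pt}\}\times C_1$ cover it. They have degree one for an
ample line bundle, so they cannot break and are minimal. Hence
$c_G(N\times M)\le\lambda_1$.

Now let $N$ be any torus, and suppose $B(c)$ packs $N\times M$. By the local Moser
argument, it still does after the form on $N$ is replaced by a nearby rational
one. So $c\le\lambda_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
A neighbourhood of $E(a)$ contains a ball of capacity greater than $a_1$. So the
stated conditions are necessary, by Lemma \ref{flag} and by volume. They are
sufficient by Theorem \ref{main3}, since $\epsilon(M,\omega)=w(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
If both factors have positive dimension, this is the case $l=1$ of Theorem
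\ref{main2}. If $M$ is a point, it is the theorem of \cite{EV}. If $T$ is a point,
Proposition \ref{chart} embeds $V(\Sigma(r))=B(r)$ for every $r<w(M)$. Hence
$w(M)^n\le\int_M\omega^n$, and $c_G(M)=w(M)$ by Lemma \ref{flag}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
Let $M_j$ be the compact dual of $\Omega_j$. By the symplectic duality of Di Scala
and Loi \cite[Theorem 1.1]{DL}, $(\Omega_j,\omega_0)$ is symplectomorphic to the
complement of the cut locus of a point in $(M_j,\omega_{FS})$. This complement is
the open Schubert cell. So $\Omega$ is symplectomorphic to $M\setminus Y$, where
$M=\prod(M_j,\lambda_j\omega_{FS})$ and $Y$ is a divisor. We have
$w(M)=\pi\min_j\lambda_j$ and $\Vol\Omega=\Vol M$. Necessity follows from Theorem
\ref{main2}, and sufficiency from Theorem \ref{main3}.
\end{proof}

\begin{remark}
The proof of Lemma \ref{flag} also applies to any projective submanifold
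$X\subset(\CP^s,\omega_{FS})$ that is covered by lines, with $w=\pi$. So the
criterion for balls in Theorem \ref{main2} holds for $N\times X$ as well.
\end{remark}

\noindent{\bf Final remarks.}
When $N$ is small, the volume inequality for balls implies the other hypothesis
of Theorem \ref{main3}. This gives the following.

\begin{cor}
Let $N$ and $(X,\omega)$ be as in Theorem \ref{main3}, with
$\dim_\R(N\times X)=2n$. If $n!\Vol(N\times X)\le\epsilon(X,\omega)^n$, then volume
is the only obstruction to packing $N\times X$ by balls. In particular, a single
ball fills all but an arbitrarily small part of its volume.
\end{cor}

In this range the width is proportional to $(\Vol N)^{1/n}$. The Seshadri
constant of a product complex structure is at most $(k!\Vol N)^{1/k}$, where
$2k=\dim_\R N$. So the inequality between the Seshadri constant and the Gromov
width, used at the end of \cite{LMZ}, can be off by an arbitrarily large factor,
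even for compact Hermitian symmetric spaces with a flat factor.

Two neighbouring problems are not settled here. The method gives no upper bound
for the Hofer--Zehnder capacity of $T\times M$, and it does not decide whether
that capacity is finite for the standard torus $T^4$. Nor does it prove Biran's
conjecture that every closed integral symplectic manifold has Gromov width at
least one.

\end{document}
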